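\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbf F}
\newcommand{\KK}{\mathbf K}
\newcommand{\EE}{\mathbf E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fM}{\mathfrak M}
\newcommand{\bZ}{\widehat Z}
\newcommand{\PT}{\mathrm{PT}}
\newcommand{\pt}{\mathrm{pt}}
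\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title[Blow-up equations for local Calabi--Yau threefolds]
{Blow-up equations for local Calabi--Yau threefolds from wall-crossing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Huang, Sun and Wang conjectured that the blow-up equations of Nakajima
and Yoshioka extend from gauge theory to the refined topological
string on local Calabi--Yau threefolds. We prove these equations for
the motivic stable pair series of a shrinkable configuration of
nonsingular rational surfaces, for every flux satisfying a numerical
inequality. The number of surfaces is arbitrary, and neither a torus
action nor a gauge theory description is needed. All local del Pezzo
surfaces and the local rational elliptic surface are special cases.
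The equations follow from a structure theorem, which is valid for all
fluxes. It also gives a recursion for the refined invariants in terms
of Poincar\'e series of moduli stacks of sheaves on the surfaces.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a nonsingular quasi-projective Calabi--Yau threefold with
compact divisors $S_1,\dots,S_g$, and let $Z(t_1,t_2;Q)$ be the
generating series of its refined stable pair invariants. One regards
$t_1,t_2$ as the weights of a torus acting on $\C^2$. The blow-up of
$\C^2$ has two fixed points, and one attaches to it the series
\begin{equation}\label{eq:star}
 \bZ_\rho=\sum_{D\in\bigoplus\Z S_i} w_\rho(D)\,
 Z(t_1,t_2/t_1;Qt_1^{\rho+D})\,Z(t_1/t_2,t_2;Qt_2^{\rho+D}).
 \tag{$*$}
\end{equation}
Here $\rho$ is a half-integral cohomology class, called the flux, and
$w_\rho(D)$ is an explicit monomial. A \emph{blow-up equation} is an
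identity $\bZ_\rho=\Lambda_\rho Z$ in which $\Lambda_\rho$ involves
only curve classes orthogonal to all $S_i$.

Nakajima and Yoshioka found equations of this form for the instanton
partition functions of $SU(r)$ gauge theory \cite{NY1,NY2}. The version
with a Chern--Simons term, conjectured in \cite{GNY}, was proved in
\cite{NY3} by wall-crossing for perverse coherent sheaves on the
blown-up plane. These partition functions correspond to one family of
toric threefolds. Grassi--Gu \cite{GG} (for $\Lambda_\rho=0$) and
Huang--Sun--Wang \cite{HSW} conjectured that such equations hold for
every local Calabi--Yau threefold. The conjecture is now a standard
tool for computing refined invariants in physics, especially for
non-toric threefolds; see \cite{KKKL}.

The obstacle to a proof is that in general no moduli space on the
blown-up plane is known which has \eqref{eq:star} as its fixed point
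formula. Zhao \cite{Zh} recently deduced the equations for the local
Hirzebruch surfaces $\mathbb F_0,\mathbb F_1,\mathbb F_2$ from those of
gauge theory, and obtained local $\PP^2$ under two further conjectures.
Fu, Guo and Zhang \cite{FGZ} proved the Nekrasov--Shatashvili limit of
the vanishing equation in the Gromov--Witten theory of local weak del
Pezzo surfaces.

We treat an arbitrary negative definite configuration of nonsingular
rational surfaces. Our main result is a structure theorem
(Theorem~\ref{thm:main}). It says that $Z$ and all the $\bZ_\rho$ solve
one system of linear equations, and that a solution is determined by
its coefficients at the classes $\mu$ with $S_i\cdot\mu\ge0$ for all
$i$. The blow-up equations follow by comparing degrees
(Theorem~\ref{thm:blowup}). A second consequence is a recursion for $Z$
(Theorem~\ref{thm:recursion}).

Let us explain the idea. The refinement parameter of $Z(t_1,t_2)$ is
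$t_1t_2$. It takes three different values in a blow-up equation, so the
equation is not an identity in one quantum torus. We read the first
factor of \eqref{eq:star} as an \emph{element} of a quantum torus with
parameter $t_2$, and the second as a \emph{vector} in a module over it.
The element counts rank one torsion free sheaves on $X$. By
wall-crossing it preserves a subspace $V$ of the module, defined by
counting sheaves on a surface $S_i$. The definition of $V$ does not
refer to stable pairs and has no visible symmetry in $t_1,t_2$. But
\eqref{eq:star} is symmetric, and comparing several fluxes shows that
this forces $Z\in V$.

Several ideas come from earlier work. Toda \cite{To2} related stable
pairs on a threefold containing $\PP^2$ to sheaves on $\PP^2$ by
wall-crossing. The divisibility in \S\ref{subsec:wall} is the one
familiar from quantum cluster algebras \cite{BZ,Na}. The Lefschetz
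motive and the variable counting degrees appear as the two equivariant
parameters in the counts of Higgs bundles in \cite{MS,Me}. The use of
three fluxes to separate unknown terms goes back to \cite{NY2}, and the
auxiliary threefolds of \S\ref{subsec:aux} are the geometric Wilson
loops of \cite{KKK,Wa}. Our wall-crossing rests on the integral
identity of Kontsevich and Soibelman \cite{KS}, in the form proved by
Descombes \cite{De}.

Some parts of the conjecture are not addressed. We do not treat singular
or irrational divisors. For $g>1$ we do not prove that every
configuration has a flux satisfying our inequality. Our recursion for
$Z$ uses the linear system, not the blow-up equations alone.

The structure theorem is stated in \S\ref{sec:main} and applied in
\S\ref{sec:appl}. Its proof takes the remaining sections. We set up the
refined counting in \S\ref{sec:count}, construct $V$ and prove its
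invariance in \S\ref{sec:wall}, and show that $Z\in V$ in
\S\ref{sec:sym}.

\section{Main result}\label{sec:main}

\subsection*{Notations}
We work over $\C$.
\begin{itemize}
\item $\FF=\Q(t_1^{1/2},t_2^{1/2})$ and $y=-t_1^{1/2}t_2^{1/2}$. The
involution $\sigma$ exchanges $t_1^{1/2}$ and $t_2^{1/2}$, and acts on
series coefficientwise.
\item $Qt^\rho$ denotes the substitution
$Q^\beta\mapsto t^{\rho\cdot\beta}Q^\beta$.
\item For a nonsingular projective rational surface $S$ with canonical
class $K$, and for $R\in\frac12K+\Pic S$, we put
\[
 \chi(S,R)=\chi\bigl(\cO_S(\tfrac12K\pm R)\bigr)
 =1+\tfrac12R^2-\tfrac18K^2 .
\]
\end{itemize}

\subsection{Partition function}
Let $X$ be a nonsingular quasi-projective threefold with a
trivialization of $K_X$. Let $Y\subset X$ be a projective subvariety
whose irreducible components are nonsingular rational surfaces
$S_1,\dots,S_g$ and possibly some rational curves. The components may
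meet in any way. We assume:
\begin{enumerate}
\item[(A1)] $X$ has orientation data (see \S\ref{subsec:stacks}).
\item[(A2)] The matrix $(\omega\cdot S_i\cdot S_j)$ is negative definite
for an ample divisor $\omega$ on $X$.
\end{enumerate}
Orientation data enter the definition of refined invariants, but their
choice will not matter. They exist if $X$ is projective or is the
canonical bundle of a surface. They also exist near the exceptional
fiber of a projective crepant resolution of an isolated Gorenstein
singularity. Condition (A2) holds whenever $Y$ can be contracted to a
point, as one sees on a hyperplane section.

For $\beta\in H_2(Y)$ let $P_n(Y,\beta)$ be the locus of stable pairs
$\cO_X\to F$ \cite{PT} with $[F]=\beta$ and $\chi(F)=n$, such that $F$
is supported set-theoretically on $Y$. Let $P(P_n(Y,\beta))$ be the
weight polynomial, in a variable $s$, of its vanishing cycle cohomology
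(see \S\ref{subsec:integral}). Put
\[
 \PT(q,s;Q)=\sum_{\beta,n}P(P_n(Y,\beta))\,q^nQ^\beta .
\]
If $Y$ contains all compact curves of $X$, this is the motivic stable
pair series of $X$, and $s=-1$ gives the usual invariants. By
Proposition~\ref{prop:rational} the coefficient of $Q^\beta$ is a
rational function, invariant under $q\mapsto q^{-1}$. Hence
\begin{equation}\label{eq:Z}
 Z(t_1,t_2;Q)=\PT\bigl(-t_1^{1/2}t_2^{-1/2},\,-t_1^{1/2}t_2^{1/2};\,Q\bigr)
\end{equation}
has coefficients in $\FF$, and $\sigma Z=Z$. An isolated
$(-1,-1)$-curve contributes
$Q/(t_1^{1/2}-t_1^{-1/2})(t_2^{1/2}-t_2^{-1/2})$, as in \cite{HSW}.

\subsection{Fluxes}
Let $\Gamma\subset H_2(Y,\Q)$ consist of the $\mu$ with
$S_i\cdot\mu\in\Z$ for all $i$. We call $\mu$ \emph{dominant} if all
$S_i\cdot\mu\ge0$, and \emph{neutral} if all $S_i\cdot\mu=0$. Let $\cA$
be the ring of series $\sum_{\mu\in\Gamma}a_\mu Q^\mu$, $a_\mu\in\FF$,
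with finitely many terms in each range $\omega\cdot\mu\le d$. Let
$\cA_0$ be the subring of series with only neutral terms.

A \emph{flux} is a class $\rho\in H^2(Y,\frac12\Z)$ such that
$\rho|_{S_i}\in\frac12K_{S_i}+\Pic S_i$ for all $i$. Put
$\chi_i(\rho)=\chi(S_i,\rho|_{S_i})$. By (A2) there is
$\lambda\in\Gamma$ with $S_i\cdot\lambda=-\chi_i(\rho)$ for all $i$. It
is unique up to a neutral class, and we fix one. For $D=\sum n_iS_i$
define
\begin{equation}\label{eq:w}
\begin{gathered}
 w_\rho(D)=(-1)^{\sum n_i}\,y^{-e(D)}\,Q^{\lambda-\rho D-D^2/2},\\
 e(D)=\rho^2D+\rho D^2+\tfrac13D^3-\tfrac1{12}\textstyle\sum n_iS_i^3 .
\end{gathered}
\end{equation}
With $N=(\rho+D+\frac12S_i)|_{S_i}\in\Pic S_i$ we have
$e(D+S_i)-e(D)=N^2$. So $e(D)$ is an integer and
\begin{equation}\label{eq:wrec}
 w_\rho(D+S_i)=-y^{-N^2}Q^{-N}w_\rho(D).
\end{equation}
The exponent $\mu$ of $Q$ in $w_\rho(D)$ satisfies
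\begin{equation}\label{eq:charge}
 S_i\cdot\mu=-\chi_i(\rho+D).
\end{equation}
We define $\bZ_\rho$ by \eqref{eq:star}. The sum converges in $\cA$ by
(A2).

\begin{Remark}
Put $t_a=e^{\ve_a}$ and $Q^\beta=e^{T\cdot\beta}$. Up to signs and a
factor independent of $D$, \eqref{eq:w} is the contribution of the
polynomial part
\[
 \frac{T^3}{6\ve_1\ve_2}+b\cdot T
 +\frac{(\ve_1+\ve_2)^2}{\ve_1\ve_2}\,b'\cdot T
\]
of the free energy, where $b\cdot S_i=-c_2(X)\cdot S_i/24$ and
$b'\cdot S_i=c_2(S_i)/24$. The substitution
$Q^\beta\mapsto(-1)^{2\rho\cdot\beta}Q^\beta$ absorbs the sign of $y$,
because $N^2\equiv2\rho\cdot N \bmod 2$. After it,
$\bZ_\rho=\Lambda_\rho Z$ is equation (1.4) of \cite{HSW} with
$\mathbf r=2\rho$.
\end{Remark}

\subsection{Structure theorem}
To each nonsingular projective rational surface $S$ we will attach
series
\[
 p_{S,k}=\sum_\beta p_{S,k,\beta}\,Q^\beta
 \qquad(k\ge0,\ p_{S,k,\beta}\in\FF),
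\]
where $\beta$ runs over the nonzero effective classes in $\Pic S$. They
are given by \eqref{eq:pi} in terms of the Poincar\'e series of the
stacks of semistable torsion free sheaves on $S$, and they do not depend
on a threefold containing $S$. Put $p_{S,k}=1$ for $k<0$. Let $\pi_i$ be
the continuous $\FF$-linear operator on $\cA$ given by
\[
 \pi_i(Q^\mu)=Q^\mu\,p_{S_i,\,S_i\cdot\mu},
\]
where classes on $S_i$ are pushed forward to $Y$. It is $\cA_0$-linear.
Put $\cV=\bigcap_i\operatorname{Ker}\pi_i$.

\begin{Theorem}\label{thm:main}
\textup{(1)} An element of $\cV$ without dominant terms is zero.

\textup{(2)} We have $Z\in\cV$, and $\bZ_\rho\in\cV$ for every flux
$\rho$.
\end{Theorem}

Part (1) follows from the shape of the $p_{S,k}$. Indeed, let
$a_\mu Q^\mu$ be a term of $f\neq0$ with $\omega\cdot\mu$ minimal. If
$S_i\cdot\mu<0$, then the coefficient of $Q^\mu$ in $\pi_if$ is $a_\mu$,
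so $f\notin\cV$. Part (2) is proved in \S\ref{subsec:proof}.

\subsection{Example}\label{subsec:example}
Let $X$ be the canonical bundle of $Y=\PP^2$, and let $\ell$ be the
class of a line. Then $Z=1+Z_1Q+\cdots$ with
\[
 Z_1=\frac{t_1t_2+1+(t_1t_2)^{-1}}
 {(t_1^{1/2}-t_1^{-1/2})(t_2^{1/2}-t_2^{-1/2})}.
\]
Take $\rho=\ell/2$ and $\lambda=0$. The term $D=0$ of \eqref{eq:star} is
$1+(Z_1+y^{-1})Q+\cdots$. The term $D=Y$ is $-y^{-1}Q+\cdots$, and the
others are $O(Q^2)$. So $\bZ_\rho=Z+O(Q^2)$. Only the constant term is
dominant, so Theorem~\ref{thm:main} gives $\bZ_\rho=Z$ to all orders.

\section{Applications -- Blow-up equations}\label{sec:appl}

In this section we assume that there are $\phi_i>0$ such that
\[
 J=-\sum\phi_iS_i \quad\text{is nef on } Y .
\]
This is the main condition in the definition of a shrinkable threefold
\cite{JKKV}. A dominant class $\mu$ has $J\cdot\mu\le0$, with equality
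only if $\mu$ is neutral.

\subsection{Unity and vanishing equations}

\begin{Theorem}\label{thm:blowup}
\textup{(1)} We have $\bZ_\rho=\Lambda_\rho Z$ for some
$\Lambda_\rho\in\cA_0$ if and only if $\bZ_\rho$ has no term $Q^\mu$
with $J\cdot\mu<0$.

\textup{(2)} This is the case if
\begin{equation}\label{eq:ineq}
 \sum_i\phi_i\,\chi_i(\rho+D)\ge0
 \quad\text{for all } D\in\textstyle\bigoplus\Z S_i .
\end{equation}
If all these inequalities are strict, then $\Lambda_\rho=0$.

\textup{(3)} If \eqref{eq:ineq} holds and $J$ is ample on $Y$, then
$\Lambda_\rho$ is the sum of the $w_\rho(D)$ over the $D$ with
$\chi_i(\rho+D)=0$ for all $i$.
\end{Theorem}

\begin{proof}
All terms of $Z$ have $J\cdot\mu\ge0$, so the condition in (1) is
necessary. Suppose that it holds. The neutral part of $Z$ is invertible
in $\cA_0$. Let $\Lambda_\rho$ be the neutral part of $\bZ_\rho$ divided
by that of $Z$. Then $\bZ_\rho-\Lambda_\rho Z\in\cV$ has no neutral term
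and no term with $J\cdot\mu<0$. So it has no dominant term, and it
vanishes by Theorem~\ref{thm:main}.

By \eqref{eq:charge}, the term of \eqref{eq:star} given by $D$ and two
effective classes $\beta,\beta'$ has
\[
 J\cdot\mu=\sum\phi_i\chi_i(\rho+D)+J\cdot(\beta+\beta').
\]
This gives (2). In (3) a neutral term must have $\beta=\beta'=0$, and
the neutral part of $Z$ is $1$.
\end{proof}

\begin{Corollary}\label{cor:surface}
Let $S$ be a nonsingular projective rational surface with $-K$ nef. Let
$X$ be its canonical bundle and $Y=S$. If $R\in\frac12K+\Pic S$
satisfies $\chi(S,R+mK)\ge0$ for all $m\in\Z$, then
$\bZ_R=\Lambda_RZ$. In particular $\bZ_{K/2}=0$.
\end{Corollary}

\begin{proof}
Take $J=-S$, and note that
$\chi(S,\frac12K+mK)=1+\frac12m(m+1)K^2>0$.
\end{proof}

For $\PP^2$ we obtain $\bZ_{\pm\ell/2}=Z$ and $\bZ_{3\ell/2}=0$. For a
rational elliptic surface, $R=\frac12K+\alpha$ satisfies the hypothesis
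when $\alpha$ is zero or one of the $240$ roots of $E_8\subset K^\perp$.

For an example with $g=2$, take the crepant resolution of $\C^3/\Z_5$
with $Y=\PP^2\cup\mathbb F_3$. Here $J=-S_1-S_2$ is ample. Let
$a\in\frac12+\Z$ and $b\in\Z$ be the degrees of $\rho$ on a line and on
a fiber. Then
\[
 2\chi_1=a^2-\tfrac14\ge0,\qquad
 2\chi_1+6\chi_2=(a+3b)^2-\tfrac14\ge0 .
\]
So all five classes of fluxes modulo $\Z S_1\oplus\Z S_2$ satisfy
\eqref{eq:ineq}. We get $\bZ_\rho=Z$ for $(a,b)=(\pm\frac12,0)$, and
$\bZ_\rho=0$ for the other three classes.

\subsection{Recursion for the refined invariants}

\begin{Theorem}\label{thm:recursion}
Suppose that $J$ is ample on $Y$, and write $Z=\sum Z_\mu Q^\mu$. For an
effective class $\mu\ne0$ there is $i$ with $S_i\cdot\mu<0$, and then
\[
 Z_\mu=-\sum_{\beta}p_{S_i,\,S_i\cdot(\mu-\beta),\,\beta}\;Z_{\mu-\beta}.
\]
The sum is over the nonzero effective $\beta\in\Pic S_i$ with
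$S_i\cdot(\mu-\beta)\ge0$. Thus $Z$ is determined by the surfaces $S_i$,
the maps $\Pic S_i\to H_2(Y)$, and the intersection numbers of the $S_i$
with $H_2(Y)$.
\end{Theorem}

\begin{proof}
Such an $i$ exists because $J\cdot\mu>0$. The formula is the coefficient
of $Q^\mu$ in $\pi_iZ=0$.
\end{proof}

\section{Refined counting}\label{sec:count}

Condition (A2) is not used again until \S\ref{subsec:proof}.

\subsection{Moduli stacks and orientations}\label{subsec:stacks}
Let $\fM_0$ be the derived stack of perfect complexes on $X$ with
compact support. Let $\fM_1$ be that of rank one perfect complexes $G$
which are line bundles outside a compact set, together with an
isomorphism $\det G\cong\cO(D)$, $D\in\bigoplus\Z S_i$. Both are
$(-1)$-shifted symplectic. See \cite{PTVV} for projective $X$, and
\cite{BD}, \cite[Theorem~4.0.8]{Pr} in general. The form is the integral
of $\ch_2$ of the universal complex against the volume form. On $\fM_1$
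the integral makes sense because $G$ is canonically $\cO(D)$ outside a
compact set. The form is additive under direct sums, and is preserved by
the derived dual and by twisting with line bundles.

We will add to an object of $\fM_1$ only objects of $\fM_0$ whose
two-dimensional support is empty or a single $S_i$. Positive powers of
$K_{S_i}$ have no sections, so the determinant of such an object is
constant in families over schemes. The sum is therefore again a family
in $\fM_1$.

\emph{Orientation data} are square roots of the determinants of the
cotangent complexes of $\fM_0$ and $\fM_1$, compatible with these direct
sums up to isomorphism \cite{KS,JU}. Suppose that $X$ is open in a
nonsingular projective $\overline X$, and that $K_{\overline X}$ has a
square root extending the trivial one on $X$. Joyce and Upmeier
\cite[\S3]{JU} construct a square root of
$\det\RHom(G,G\otimes K_{\overline X}^{1/2})$ on the stack of all
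perfect complexes on $\overline X$, compatible with direct sums. On
$\fM_1$ the trace part of this complex is constant, and the trace-free
part is supported in $X$. So (A1) holds.

This applies when $X$ is projective. It applies to the canonical bundle
of a surface, since the canonical divisor of $\PP(\cO\oplus K_S)$ is
$-2$ times the divisor at infinity. For an isolated Gorenstein
singularity with a projective crepant resolution, take a projective
model with no other singular point. Its double cover branched along a
general member of $|2(K+2L)|$, with $L$ sufficiently ample, has
canonical class $2(K+L)$. Resolving its two singular points gives (A1)
on an \'etale neighborhood of the exceptional fiber, for a suitable
volume form.

\subsection{The integral identity}\label{subsec:integral}
The objects without negative self-extensions form open substacks of
$\fM_0$ and $\fM_1$. Their truncations are oriented d-critical Artin
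stacks with affine stabilizers. They carry the Donaldson--Thomas
monodromic mixed Hodge module $\varphi$ \cite{BBBJ,De}. By a
\emph{family} we mean a constructible subset $\cN$ of finite type whose
members are zero or line bundles outside $Y$. Put
\[
 P(\cN)=\sum_{i,m}(-1)^i(-s)^m\dim\operatorname{gr}^W_mH^i_c(\cN,\varphi)
 \in\Q(s).
\]
This is additive in $\cN$. Define $P^{\mathrm{cl}}(\cN)$ in the same way
with the constant sheaf, so that $P^{\mathrm{cl}}(\mathbb A^1)=s^2$.

We use the following result \cite[Theorem~1.2]{De}; see also
\cite{Bu,KPS}. Let $\mathfrak X$ be an oriented d-critical stack which
is quasi-separated, locally of finite type, and has affine stabilizers.
Consider its stacks of graded and filtered points,
$\operatorname{Grad}\xleftarrow{\mathrm{gr}}\operatorname{Filt}
\xrightarrow{\mathrm{ev}}\mathfrak X$. Then
\[
 \mathrm{gr}_!\,\mathrm{ev}^*\varphi_{\mathfrak X}\cong
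 \varphi_{\operatorname{Grad}}\otimes\mathbb L^{\mathrm{Ind}/2},
\]
where $\operatorname{Grad}$ has the induced orientation and
$\mathrm{Ind}$ is the rank of the positive part of the tangent complex.

\begin{Proposition}\label{prop:hall}
Let $\cN',\cN'',\cN$ be families of objects in the heart of one
t-structure, with $\chi(G',G'')=\chi$ for all $G'\in\cN'$, $G''\in\cN''$.
Suppose that every extension $0\to G'\to G\to G''\to0$ lies in $\cN$,
and that every $G\in\cN$ has exactly one such subobject $G'$. Then
$P(\cN)=s^{\chi}P(\cN')P(\cN'')$.
\end{Proposition}

\begin{proof}
Restrict the isomorphism above to
$\cN'\times\cN''\subset\operatorname{Grad}$, where $\mathrm{Ind}=\chi$.
The d-critical structure and the orientation are compatible with direct
sums, so $\varphi_{\operatorname{Grad}}=\varphi\boxtimes\varphi$ there by
the Thom--Sebastiani theorem. By assumption $\mathrm{ev}$ gives an
equivalence between the groupoids of $\C$-points of
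$\mathrm{gr}^{-1}(\cN'\times\cN'')$ and of $\cN$. Hence it is an
isomorphism after stratification. Now take weight polynomials.
\end{proof}

\begin{Lemma}\label{lem:orient}
\textup{(1)} $P(\cN)$ is independent of the orientation data. It is
unchanged by the derived dual, by twisting with $\cO(S_i)$, and on
$\fM_0$ by twisting with any line bundle.

\textup{(2)} Let $S=S_i$, and let $H$ be ample on $S$ with
$K_S\cdot H<0$. If $\cN$ consists of slope semistable torsion free
sheaves on $S$ of class $\alpha$, then
$P(\cN)=s^{\chi_S(\alpha,\alpha)}P^{\mathrm{cl}}(\cN)$.
\end{Lemma}

\begin{proof}
(1) Two choices differ by a $\Z/2$-torsor which is additive under direct
sums. It is then additive in exact triangles, since an extension
degenerates to the direct sum over $\mathbb A^1$. For a field
$k\supset\C$ it therefore defines a homomorphism
$G_0(Y_k)\to k^\times/k^{\times2}$ on the Grothendieck group of coherent
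sheaves. This homomorphism kills the classes defined over $\C$. These
generate $G_0(Y_k)$, because the components of $Y$ are nonsingular
rational surfaces and rational curves. Our rank one objects are obtained
from $\cO_X$ by triangles whose third terms are supported on components
of $Y$. So the torsor is trivial at every field-valued point of $\cN$.

Stratify $\cN$ by quotients $[U/\mathrm{GL}_n]$ with $U$ a variety. The
torsor is trivial on a stratification of $U$, so it does not change $P$.
The dual and the twists preserve the d-critical structures and carry
orientation data to orientation data. This gives the second assertion.

(2) For sheaves on $S$ there is an exact triangle
\[
 \RHom_S(F,F')\to\RHom_X(F,F')\to\RHom_S(F',F)^\vee[-3],
\]
compatible with Serre duality. It makes $\det\RHom_S(F,F)$ an
orientation over the stack of sheaves on $S$, compatible with direct
sums. By the argument of (1) we may compute with this orientation. If
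$F$ is semistable, then $\Hom(F,F\otimes K_S)=0$. Hence
$\Ext^2_S(F,F)=0$ and $\Ext^1_S(F,F)=\Ext^1_X(F,F)$. So near $F$ the
stacks of sheaves on $S$ and on $X$ coincide, and are smooth of
dimension $-\chi_S(\alpha,\alpha)$. The orientation is the standard one
of a smooth stack, so $\varphi$ is the constant sheaf twisted by
$\mathbb L^{\chi_S(\alpha,\alpha)/2}$.
\end{proof}

\subsection{Stable pairs and ideal sheaves}\label{subsec:pairs}
Fix $S=S_i$. To a $1$-cycle on $Y$ we attach a pair $(W,\beta)$. Here
$\beta\in\Pic S$ is the class of the part contained in $S$, and
$W\in H_2(Y)$ is the class of the rest. This pair is additive and
constructible in families. Accordingly $\PT=\sum_WQ^W\PT_W$ and
$Z=\sum_WQ^WZ_W$, where $\PT_W$ and $Z_W$ are series over the effective
classes in $\Pic S$. Define $\mathrm{DT}_W$ in the same way from ideal
sheaves of subschemes of dimension $\le1$ supported on $Y$.

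\begin{Proposition}\label{prop:rational}
\textup{(1)} $\mathrm{DT}_W=M\cdot\PT_W$ for some
$M\in1+q\,\Q(s)[[q]]$.

\textup{(2)} The coefficients of $\PT_W$ are Laurent expansions of
rational functions of $q$ which are invariant under $q\mapsto q^{-1}$.
\end{Proposition}

\begin{proof}
We follow the numerical case \cite{Br,To1}, in the language of
\cite{BCR}. Let $\cC$ be the category of sheaves of dimension $\le1$
supported on $Y$. Consider complexes $I$ in degrees $0,1$ such that
$H^0(I)$ is an ideal with $\cO_X/H^0(I)\in\cC$, and $H^1(I)\in\cC$.
Together with $\cC[-1]$, they lie in a tilt of $\operatorname{Coh}X$.
For a torsion pair $(\cT,\cF)$ on $\cC$, call $I$ a $\cT$-pair if
$\Hom(\cT[-1],I)=0=\Hom(I,\cF[-1])$.

Let $\cT_\infty$ consist of the zero-dimensional sheaves. For irrational
$c$ let $\cT_c$ be generated by $\cT_\infty$ and the semistable sheaves
with $\chi(F)/\omega\cdot[F]>c$. We recall three facts from
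\cite{To1,BCR}. They concern only sheaves, and apply on any
compactification of $X$.
\begin{enumerate}
\item[(a)] The $0$-pairs are the ideal sheaves, and the
$\cT_\infty$-pairs are the stable pairs.
\item[(b)] Let $\cT\subset\cT'$ and $\cW=\cT'\cap\cF$. The $I$ with
$\Hom(\cT[-1],I)=0=\Hom(I,\cF'[-1])$ are, uniquely, the extensions with
a $\cT$-pair as subobject and quotient in $\cW[-1]$. They are also,
uniquely, the extensions with subobject in $\cW[-1]$ and a $\cT'$-pair
as quotient.
\item[(c)] The derived dual exchanges $\cT_c$-pairs and
$\cT_{-c}$-pairs. It keeps the cycle and changes the sign of $n$.
\end{enumerate}
Write $L_\cT$ and $G_\cW$ for the generating series of $\cT$-pairs and
of $\cW$, graded by $n$ and $(W,\beta)$. By (b) and
Proposition~\ref{prop:hall},
\begin{equation}\label{eq:pairwall}
 L_\cT(q)\,G_\cW(q/s)=G_\cW(qs)\,L_{\cT'}(q).
\end{equation}
The case $0\subset\cT_\infty$ gives (1).

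Put $L_c=L_{\cT_c}$ and apply (b) to $\cT_\infty\subset\cT_c$. It shows
that the $\cT_c$-pairs of a given class form a family, that $n$ is
bounded below for each $(W,\beta)$, and that $L_c\to\PT$ $q$-adically as
$c\to\infty$. By (c) and Lemma~\ref{lem:orient},
$L_{-c}(q)=L_c(q^{-1})$. So the coefficients of $L_c$ are Laurent
polynomials in $q$.

Fix $c$. Twisting by $\cO(\omega)$ raises slopes by $1$. So
\eqref{eq:pairwall} gives $L_{c+m+1}=u(Qq^{m\omega})L_{c+m}$ for all
$m\in\Z$, where $u$ has constant term $1$ and Laurent polynomial
coefficients. The equation $U(Q)=u(Q)U(Qq^\omega)$ has a unique solution
with constant term $1$ and coefficients in $\Q(q,s)$, found by induction
on the degree. Then $U(Qq^{m\omega})L_{c+m}$ has rational coefficients
and is independent of $m$. Letting $m\to\infty$, its expansion at $q=0$
is $\PT(q)$. Letting $m\to-\infty$, its expansion at $q=\infty$ is
$\PT(q^{-1})$. This proves (2).
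\end{proof}

\section{Wall-crossing formula}\label{sec:wall}

Fix $S=S_i$ with canonical class $K$, and an ample divisor $H$ on $S$
with $K\cdot H<0$. It need not extend to $X$. From now on
\[
 s=-t_2^{1/2}.
\]
By \eqref{eq:Z} we then have
\begin{equation}\label{eq:firstfactor}
 Z_W(t_1,t_2/t_1;Q)=\PT_W(t_1/s,s;Q).
\end{equation}

\subsection{A module over the quantum torus}
The monomial $Q^\beta t_1^n$, with $\beta\in\Pic S$ and
$n\in\frac12\Z$, has \emph{degree} $H\cdot\beta$ and \emph{order} $n$.
A formal sum is \emph{admissible} if its degrees are bounded below and,
for all $d,n$, it has finitely many terms of degree $\le d$ and order
$\le n$. For $k\in\Z$ let $\cR(k)$ be a copy of the space of admissible
sums with coefficients in $\Q(s)$. It is a vector space over
$\KK=\Q(s)((t_1^{1/2}))$, which contains $\FF$.

In $\cR(k)$ we give $Q^\beta$ the \emph{charge} $K\cdot\beta+k$. Let
$\cR_+(k)$ and $\cR_-(k)$ be the parts of charge $\ge0$ and $<0$. Call
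an element \emph{rational} if in each degree only finitely many $\beta$
occur, with coefficients in $\FF$. We regard $Z_W$ as a rational element
of $\cR(S\cdot W)$.

For $R\in\frac12K+\Pic S$ put $T_Rf=f(t_1/t_2,t_2;Qt_2^R)$. For rational
$f\in\cR(j)$ and any $f'\in\cR(k)$, define an element of
$\cR(j+k-\chi(S,R))$ by
\begin{equation}\label{eq:B}
 B_R(f,f')=\sum_{m\in\Z}w_m\,f(t_1,t_2/t_1;Qt_1^{R+mK})\;T_{R+mK}f' .
\end{equation}
Here $w_0=1$ and, with $N_m=R+(m+\frac12)K$,
\begin{equation}\label{eq:wm}
 w_{m+1}=-t_1^jt_2^k\,y^{-N_m^2}Q^{-N_m}w_m .
\end{equation}
The degree of $w_m$ is $-mR\cdot H-\frac12m^2K\cdot H$, so the sum
converges. If $f'$ is rational too, then so is $B_R(f,f')$, and
\begin{equation}\label{eq:Bsym}
 \sigma B_R(f,f')=B_R(\sigma f',\sigma f).
\end{equation}

Write $\alpha\in K_0(S)$ as $(r,c,h)=(\operatorname{rk},c_1,\ch_2)$, and
give it degree $-H\cdot c$ and order $-h$. Define a $\KK$-linear
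operator on $\cR(k)$ by
\begin{equation}\label{eq:xalpha}
 x^\alpha Q^\beta=(-s)^r\,s^{r(2\kappa-K\cdot c)}\,t_1^{-h}Q^{\beta-c},
\end{equation}
where $\kappa$ is the charge of $Q^\beta$. Then
\[
 x^\alpha x^{\alpha'}=s^{\langle\alpha,\alpha'\rangle}x^{\alpha+\alpha'},
 \qquad \langle\alpha,\alpha'\rangle=K\cdot(r'c-rc').
\]
By Riemann--Roch, $\langle\ ,\ \rangle$ is the Euler form on $X$.
Admissible sums of the symbols $x^\alpha$ form a ring, which acts on
each $\cR(k)$. Put $\gamma=(1,0,0)$ and $x=x^\gamma$. On monomials of
charge $\kappa$, the operator $x$ is the scalar $-st_2^\kappa$.

Some identities below hold in the larger ring of sums
$\sum x^\alpha f_\alpha(x)$ over $\alpha\in K_0(S)/\Z\gamma$, which are
admissible in $\alpha$ and have $f_\alpha\in\Q(s)((x))$. This ring does
not act on $\cR(k)$.

\subsection{Sheaves on the surface}
Fix $R$ and put $E=\cO_S(\frac12K-R)$. A sheaf $F$ on $X$ supported
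set-theoretically on $S$ has a class in $K_0(S)$ by d\'evissage. We
write $[F]=(r,c,h)$ for this class \emph{multiplied by $E^{-1}$}, so that
$[E]=\gamma$. The slope of $F$ is $H\cdot c/r$.

If $F$ is pure of dimension two and semistable, then $F(-S)$ is
semistable of larger slope. So $F(-S)\to F$ vanishes, and $F$ is a
torsion free sheaf on $S$. Let $\cF_1$ consist of $0$ and the pure
two-dimensional sheaves supported on $S$ whose Harder--Narasimhan slopes
are $\le0$. Put
\[
 \cF_0=\{F\in\cF_1\mid\Hom(E,F)=0\}.
\]
Both classes are closed under subsheaves and extensions.

\begin{Lemma}\label{lem:bounded}
\textup{(1)} Every $F\in\cF_1$ has a unique subsheaf $E^{\oplus l}$ with
quotient in $\cF_0$.

\textup{(2)} The members of $\cF_0$ of degree $\le d_0$ and order
$\le n_0$ are bounded. A nonzero member has positive degree, or has
degree $0$ and positive order.
\end{Lemma}

\begin{proof}
(1) A nonzero map $E\to F$ is injective. Every subsheaf of $F/E$ has
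$H\cdot c\le0$, since its preimage does, and $F/E$ has no
zero-dimensional subsheaf, since $\Ext^1(\cO_p,E)=0$ for a point $p$.
Hence $F/E\in\cF_1$. Repeat this and use $\Ext^1_X(E,E)=0$. The subsheaf
obtained must be the image of $\Hom(E,F)\otimes E$.

(2) Let $G$ be a Harder--Narasimhan factor of $F\in\cF_0$, twisted by
$E^{-1}$. Let $r$, $d$, $n$ be its rank, degree and order. Then $d\ge0$,
and at most one factor has $d=0$. That factor is a subsheaf of $F$, so
$H^0(G)=0$ in all cases. Let $c_\perp$ be the component of $c_1(G)$
orthogonal to $H$. The Bogomolov inequality and the Hodge index theorem
give
\[
 0\le-c_\perp^2\le d^2+2rn .
\]
Thus $n\ge-d^2/2$. As there are at most $d_0+1$ factors, it suffices to
bound the $G$ with $d$ and $n$ bounded.

If $r>d$, the slope of $G$ exceeds $K\cdot H$, so $H^2(G)=0$. Then
$\chi(G)\le0$, which says
\[
 r\le n+\tfrac12K\cdot c_1(G).
\]
The right side is $O(\sqrt r)$ by the first inequality. So $r$ and
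$c_1(G)$ are bounded, and semistable sheaves of a fixed class are
bounded \cite{HL}. If $d=0$ and $n\le0$, the two inequalities give
$c_1(G)=0$ and $r\le0$, which is impossible.
\end{proof}

Put $A_a=\sum_\alpha P(\cF_a(\alpha))x^\alpha$ for $a=0,1$. By
Lemma~\ref{lem:bounded}(2), $A_0$ is admissible and has an admissible
inverse, given by the geometric series. The sheaves $E^{\oplus l}$
contribute
\[
 \EE(x)=\sum_{l\ge0}\frac{s^{l^2}x^l}{\prod_{i=0}^{l-1}(t_2^l-t_2^i)},
 \qquad \EE(x)=(1+x/s)\,\EE(x/t_2).
\]
Apply Proposition~\ref{prop:hall} to Lemma~\ref{lem:bounded}(1) and to
Harder--Narasimhan filtrations. With Lemma~\ref{lem:orient}(2) we get
\begin{equation}\label{eq:A}
 \EE(x)A_0=A_1=\prod_{\nu\le0}\Bigl(1+\sum_{\text{slope}(\alpha)=\nu}
 s^{\chi_S(\alpha,\alpha)}P^{\mathrm{cl}}(\fM^{ss}_S(\alpha))\,x^\alpha\Bigr).
\end{equation}
Here $\fM_S^{ss}(\alpha)$ is the stack of slope semistable torsion free
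sheaves on $S$, and $\nu$ decreases from left to right. So $A_0$ depends
only on $S$ and $H$, and not on $X$ or $R$. Define
\[
 V(k)=\{f\in\cR(k)\mid A_0f\in\cR_+(k)\}.
\]

\begin{Theorem}\label{thm:wall}
Let $j=S\cdot W$. For all $R$ and $k$ we have
\[
 B_R\bigl(Z_W,V(k)\bigr)\subset V\bigl(j+k-\chi(S,R)\bigr).
\]
\end{Theorem}

The proof takes the next two subsections.

\subsection{Rank one sheaves}
Let $\cN$ be the set of sheaves $I_C(mS)$, where $m\in\Z$ and $I_C$ is
an ideal sheaf counted by $\mathrm{DT}_W$. Let $\cM_a$ be the set of
sheaves $G$ whose torsion subsheaf lies in $\cF_a$ and whose torsion
free quotient lies in $\cN$.

We adjoin to $K_0(S)$ a symbol $o$, with
\[
 \langle o,\alpha\rangle=h-R\cdot c+r\bigl(\chi(S,R)-j\bigr).
\]
Outside $S$, a sheaf $G\in\cM_a$ is the ideal of a subscheme. Let $C_0$
be the closure of this subscheme. Both $G$ and $I_{C_0}$ contain
$I_{C_0}(-lS)$ for large $l$. The difference of the two quotients is a
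class $[G]-[I_{C_0}]\in K_0(S)$. Put
\[
 v(G)=o-\chi(\cO_{C_0})\,\pt+\bigl([G]-[I_{C_0}]\bigr).
\]
This is additive in short exact sequences in which one term is supported
on $S$. Riemann--Roch gives $\chi(G,F)=\langle v(G),[F]\rangle$ for $F$
supported on $S$. The degree and order of $o+\alpha$ are those of
$\alpha$.

Let $x^o$ act as $T_R\colon\cR(k)\to\cR(k+j-\chi(S,R))$. From
\eqref{eq:xalpha} we get
$x^ox^\alpha=t_2^{\langle o,\alpha\rangle}x^\alpha x^o$. So the
multiplication rule extends to the operators
$x^{o+\alpha}=s^{-\langle o,\alpha\rangle}x^ox^\alpha$. Put
$\tau=\sum_vP(\cN(v))x^v$.

\begin{Lemma}\label{lem:tau}
The sum $\tau$ is admissible, and
$\tau f=M(t_1/s)\,B_R(Z_W,f)$ for $f\in\cR(k)$.
\end{Lemma}

\begin{proof}
Put $o_m=v(I_{C_0}(mS))+\chi(\cO_{C_0})\pt$. We claim that
$x^{o_m}=w_mT_{R+mK}$. This is clear for $m=0$. Write $N=N_m$. The class
\[
 \alpha=o_{m+1}-o_m=[\cO_S((m+1)K)]-j\,\pt=(1,N,\tfrac12N^2-j)
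\]
has $\langle o_m,\alpha\rangle=\chi(K_S)-2j=1-2j$. Hence
$x^{o_{m+1}}=s^{2j-1}x^{o_m}x^\alpha$. By \eqref{eq:xalpha},
\[
 x^\alpha Q^\beta=-s^{1+2k+2K\cdot\beta-K\cdot N}\,t_1^{j-N^2/2}Q^{\beta-N}.
\]
Using $R+mK=N-\frac12K$ and $N^2\equiv K\cdot N\bmod2$, we find
\[
 s^{2j-1}T_{R+mK}\,x^\alpha
 =-t_1^jt_2^k\,(st_1^{1/2})^{-N^2}Q^{-N}\,T_{R+(m+1)K}.
\]
Since $st_1^{1/2}=y$, the factor is that of \eqref{eq:wm}. So the claims
for $m$ and $m+1$ are equivalent.

Now let $C$ have class $(W,\beta)$ and $\chi(\cO_C)=n$. Then
$v(I_C(mS))=o_m-\alpha'$ with $\alpha'=(0,\beta,n+(R+mK)\cdot\beta)$, and
$\langle o_m,\alpha'\rangle=n$. Hence
\[
 x^{v(I_C(mS))}=(t_1/s)^n\,t_1^{(R+mK)\cdot\beta}Q^\beta\,w_mT_{R+mK}.
\]
Bounds on degree and order leave finitely many $m$, $\beta$ and $n$. The
twist by $mS$ does not change $P$, by Lemma~\ref{lem:orient}. Now sum,
using Proposition~\ref{prop:rational}(1) and \eqref{eq:firstfactor}.
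\end{proof}

\subsection{Proof of Theorem~\ref{thm:wall}}\label{subsec:wall}
Put $\cN_a=\{G\in\cM_a\mid\Hom(G,\cF_a)=0\}$.

\begin{Lemma}\label{lem:N}
\textup{(1)} Every $G\in\cM_a$ has a unique subsheaf $G'\in\cN_a$ with
$G/G'\in\cF_a$. Conversely, every such extension lies in $\cM_a$.

\textup{(2)} For $a=0$ and for $a=1$, the members of $\cN_a$ of degree
$\le d_0$ and order $\le n_0$ form a family.
\end{Lemma}

\begin{proof}
(1) Let $I$ be the torsion free quotient of $G$. For large $l$ the sheaf
$I(-lS)$ embeds in $G$, with quotient supported on $S$. Every member of
$\cF_a$ is an iterated extension of semistable torsion free sheaves on
$S$ of slope $\le0$. A map from $I(-lS)$ to such a sheaf factors through
$(I|_S/\text{torsion})\otimes K^{-l}$. All Harder--Narasimhan slopes of
the latter are positive for large $l$, because $K\cdot H<0$. So
$\Hom(I(-lS),\cF_a)=0$.

Now $\cF_a$ is the torsion free class of a torsion pair on the
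noetherian category of sheaves supported on $S$. Let $G'$ be the
preimage of the torsion part of $G/I(-lS)$. Then $G'\in\cN_a$ and
$G/G'\in\cF_a$. Uniqueness follows from $\Hom(\cN_a,\cF_a)=0$.
Conversely, the torsion subsheaf of such an extension $G$ is an
extension of a subsheaf of $G/G'$ by the torsion of $G'$, so it lies in
$\cF_a$. The torsion free quotient of $G$ agrees with $G'$ outside $S$,
so it lies in $\cN$.

(2) The members of $\cM_a$ of a fixed class form a family, by
Lemmas~\ref{lem:bounded} and \ref{lem:tau}. Those outside $\cN_a$ are
the extensions of nonzero members of $\cF_a$ by members of $\cM_a$, and
finitely many classes occur in these. So $\cN_a$ is constructible, and
it remains to prove boundedness.

By the same lemmas the members of $\cM_0$ of bounded degree and order
are bounded. This settles $a=0$. Let $G\in\cN_1$. By
Lemma~\ref{lem:bounded}(1) there is an exact sequence
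\[
 0\to E^{\oplus l}\to G\to G''\to0,\qquad G''\in\cM_0,
\]
and $G''$ has the same degree and order as $G$. Since $\Hom(G,E)=0$, we
have $l\le\dim\Ext^1(G'',E)$. So $l$ is bounded as well.
\end{proof}

Thus $\tau_a=\sum_vP(\cN_a(v))x^v$ is admissible for $a=0,1$. We count
$\cM_a$ once by its definition and once by Lemma~\ref{lem:N}(1).
Proposition~\ref{prop:hall} gives $A_a\tau=\tau_aA_a$. Since
$A_1=\EE(x)A_0$, we obtain
\begin{equation}\label{eq:conj}
 \tau=A_0^{-1}\tau_0A_0,\qquad \EE(x)\,\tau_0=\tau_1\,\EE(x).
\end{equation}
By the first equation and Lemma~\ref{lem:tau}, it remains to show that
$\tau_0$ maps $\cR_+$ to $\cR_+$.

Write $\tau_a=\sum_vx^vf_{a,v}(x)$, where $v$ runs over representatives
modulo $\Z\gamma$. The $f_{a,v}$ are Laurent \emph{polynomials}, because
$\tau_a$ is admissible and $\gamma$ has degree and order $0$. Let
$p=\langle v,\gamma\rangle$. Then $x\,x^v=t_2^{-p}x^vx$, so $x^v$ lowers
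the charge by $p$. If $p\le0$, the term $x^vf_{0,v}(x)$ maps $\cR_+$ to
$\cR_+$. If $p>0$, the second equation of \eqref{eq:conj} gives
\[
 f_{0,v}(x)=f_{1,v}(x)\,\frac{\EE(x)}{\EE(t_2^{-p}x)}
 =f_{1,v}(x)\prod_{\kappa=0}^{p-1}\Bigl(1+\frac{x}{s\,t_2^{\kappa}}\Bigr).
\]
Since $x$ acts by $-st_2^\kappa$ in charge $\kappa$, the operator
$f_{0,v}(x)$ kills the charges $0,\dots,p-1$. So $x^vf_{0,v}(x)$ maps
$\cR_+$ to $\cR_+$ in this case too. This proves
Theorem~\ref{thm:wall}.

\begin{Remark}
Here is the first instance of $Z\in V(0)$, for $\PP^2$. The lowest term
of $Z_1Q$ in \S\ref{subsec:example} is
$s^{-2}t_1^{-1/2}Q/(s-s^{-1})$. The sheaf $\cO(-1)$ contributes
$x^{(1,-\ell,1/2)}/(s-s^{-1})$ to $A_0$. By \eqref{eq:xalpha} it sends
$1$ to the negative of that term. So the two cancel in $A_0Z$.
\end{Remark}

\section{Exchange of $t_1$ and $t_2$}\label{sec:sym}

\subsection{Choice of the polarization}
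Call $R\in\frac12K+\Pic S$ \emph{small} if $\chi(S,R)=0$ and
$|R\cdot H|<-\frac12K\cdot H$. Then $-R$ is small, and $w_m$ has
positive degree for all $m\ne0$. For $S=\PP^2$ and $H=\ell$, the classes
$\pm\ell/2$ are small.

\begin{Lemma}\label{lem:three}
Let $S\not\cong\PP^2$. There is an ample $H$ with $K\cdot H<0$ such
that, for every $\beta\ne0$ in $\Pic S$, the number $R\cdot\beta$ takes
at least three values as $R$ runs over the small classes.
\end{Lemma}

\begin{proof}
Write $S$ as an iterated blow-up of a Hirzebruch surface. Let $\Phi$ and
$\Sigma$ be the pull-backs of a fiber and a section, and let $e_l$ be
the total transforms of the exceptional curves. They form a basis of
$\Pic S$. Take $H=H_0+n\Phi$ with $H_0$ ample and $n$ large, so that
$-K\cdot H=2n+O(1)$. Each of the classes
\[
 C=\Phi,\quad e_l,\quad\Phi-e_l,\quad\Sigma,\quad\Sigma+\Phi,\quad\Sigma+2\Phi
\]
is effective, with $C^2+K\cdot C=-2$ and $C\cdot\Phi\le1$. So
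$0<C\cdot H<-K\cdot H$, and $\pm(C+\frac12K)$ is small.

If $\Phi\cdot\beta\ne0$, use the last three classes. If
$\Phi\cdot\beta=0$ and $e_l\cdot\beta\ne0$ for some $l$, use the first
three. Otherwise $\beta=a\Phi$ with $a\ne0$. Then
$\pm(\Phi+\frac12K)$ and $\Sigma+\frac12K$ give the values $\mp a$ and
$0$.
\end{proof}

We fix such an $H$, and take $H=\ell$ for $\PP^2$. Let $\Pi$ be the
projection of $\cR(k)$ onto $\cR_-(k)$ along $\cR_+(k)$. By
Lemma~\ref{lem:bounded}(2), $\Pi A_0$ is invertible on $\cR_-(k)$, again
by the geometric series. Put
\begin{equation}\label{eq:pi}
 \pi=\bigl(\Pi A_0|_{\cR_-(k)}\bigr)^{-1}\Pi A_0,\qquad
 p_{S,k}=\pi(1)\in\cR(k).
\end{equation}
Then $\pi$ is the projection onto $\cR_-(k)$ with kernel $V(k)$. It is
$\KK$-linear and does not lower degrees. Multiplication by $Q^\beta$
from $\cR(k+K\cdot\beta)$ to $\cR(k)$ preserves charges, so it commutes
with the $x^\alpha$ and with $\pi$.

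\subsection{Auxiliary threefolds}\label{subsec:aux}

\begin{Lemma}\label{lem:z}
For every $j\ge0$ there is a rational $z_j\in\cR(j)$ with
$\sigma z_j=z_j$, such that $z_j-1$ is supported on nonzero effective
classes and
\[
 B_R\bigl(z_j,V(k)\bigr)\subset V\bigl(j+k-\chi(S,R)\bigr)
 \quad\text{for all $R$ and $k$.}
\]
\end{Lemma}

\begin{proof}
Let $S'$ be the blow-up of $S$ at $j$ distinct points. Embed it as the
zero section in $\PP(\cO\oplus K_{S'})$, and let $D_\infty$ be the
divisor at infinity. The exceptional curves are $(-1,-1)$-curves. For
large $n$ the divisor $D_\infty+nH$ is semiample and contracts exactly
these curves. They all have intersection $-1$ with $S'$, so their flop
$\overline X_j$ is projective. Its canonical divisor is $-2D_\infty$.
Hence $X_j=\overline X_j\setminus D_\infty$ is Calabi--Yau and satisfies
(A1).

The strict transform of $S'$ is $S$. The flopped curves
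$C_1,\dots,C_j$ are disjoint, and each meets $S$ transversally in one
point. Take $Y=S\cup\bigcup C_l$ and $W=\sum[C_l]$. The coefficient of
$Q^0$ in $\PT_W$ is $q^j+\cdots$, so it is nonzero. Let $z_j$ be $Z_W$
divided by its coefficient of $Q^0$. The assertions follow from
Proposition~\ref{prop:rational} and Theorem~\ref{thm:wall} for $X_j$,
because $V(k)$ does not depend on the threefold.
\end{proof}

By induction on the degree, a rational $f\in\cR(k)$ can be written
uniquely as
\begin{equation}\label{eq:piprime}
 f=\sum_{K\cdot\beta+k\ge0}c_\beta\,Q^\beta z_{K\cdot\beta+k}+\pi'f,
\end{equation}
where $c_\beta\in\FF$ and $\pi'f\in\cR_-(k)$ is rational. The projection
$\pi'$ commutes with $\sigma$.

\subsection{The two projections agree}

\begin{Theorem}\label{thm:sym}
We have $z_k\in V(k)$ for all $k\ge0$. Hence $\pi=\pi'$ on rational
elements.
\end{Theorem}

\begin{proof}
Suppose not. Let $d\ge0$ be the least degree in which some $\pi z_k$ is
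nonzero, and let $\delta_k\in\cR_-(k)$ be the part of $\pi z_k$ of
degree $d$. We write $\equiv$ for equality modulo terms of degree $>d$.

Let $f\in\cR(k)$ be rational, and suppose that $f-c$ has positive degree
for a constant $c$, where $c=0$ if $k<0$. Applying $\pi$ to
\eqref{eq:piprime} gives
\begin{equation}\label{eq:compare}
 \pi'f\equiv\pi f-c\,\delta_k .
\end{equation}
Since $z_k-\pi z_k\in V(k)$, Lemma~\ref{lem:z} gives
\begin{equation}\label{eq:piB}
 \pi B_R(z_j,z_k)=\pi B_R(z_j,\pi z_k).
\end{equation}
For small $R$, the element $B_R(z_j,z_k)-1$ has positive degree, and
$B_R(z_j,\pi z_k)\equiv T_R\delta_k$. Therefore
\begin{equation}\label{eq:key}
 \pi'B_R(z_j,z_k)\equiv\pi(T_R\delta_k)-\delta_{j+k}
 \quad\text{in }\cR(j+k).
\end{equation}
If $j=0$, then $T_R\delta_k\in\cR_-(k)$, and $\pi$ can be omitted on the
right.

\emph{Step 1: $\delta_0=0$.} Let $\delta(t_1,t_2)\in\KK$ be the
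coefficient of $Q^\beta$ in $\delta_0$, where $K\cdot\beta<0$. Put
$\delta'=\delta(t_1/t_2,t_2)$. For $j=k=0$ the left side of
\eqref{eq:key} is rational, and $\sigma$-invariant by \eqref{eq:Bsym}.
So $t_2^{R\cdot\beta}\delta'-\delta$ is a $\sigma$-invariant element of
$\FF$ for every small $R$. Taking differences, the same holds for
\[
 (t_2^{R\cdot\beta}-t_2^{R'\cdot\beta})\,\delta'
 \qquad(R,R'\text{ small}).
\]
If $S\not\cong\PP^2$, Lemma~\ref{lem:three} provides two of these
factors whose ratio is a nonconstant function of $t_2$ alone. Such a
ratio is not $\sigma$-invariant. Hence $\delta'=0$.

For $S=\PP^2$ and $\beta=b\ell$, the small classes provide the factor
$t_2^{b/2}-t_2^{-b/2}$. For a second factor take $R=-\frac12K$. Then
$w_0=1$, $w_1=-1$, and the other $w_m$ have positive degree. So
$B_R(z_0,z_0)\in\cR(-1)$ has positive degree. By \eqref{eq:compare} and
\eqref{eq:piB},
\[
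 \pi'B_R(z_0,z_0)\equiv(T_{-K/2}-T_{K/2})\,\delta_0 .
\]
This provides the factor $t_2^{3b/2}-t_2^{-3b/2}$, and again
$\delta'=0$.

\emph{Step 2: $\delta_k=0$ for $k>0$.} By Step 1 and \eqref{eq:key}, for
small $R$,
\[
 \pi'B_R(z_k,z_0)\equiv-\delta_k,\qquad
 \pi'B_R(z_0,z_k)\equiv T_R\delta_k-\delta_k .
\]
The left sides are exchanged by $\sigma$. So $T_R\delta_k$ does not
depend on the small class $R$. Every $\beta$ occurring in $\delta_k$ is
nonzero, so $R\cdot\beta$ takes at least two values. Hence
$\delta_k=0$.

This contradicts the choice of $d$. The last assertion follows from
\eqref{eq:piprime}.
\end{proof}

In particular $p_{S,k}=\pi'(1)$. By \eqref{eq:piprime} it has the form
stated in \S\ref{sec:main}, and it does not depend on our choice of $H$.
Moreover the rational elements of $V(k)$ are stable under $\sigma$, and
the part of lowest degree of such an element lies in $\cR_+(k)$.

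\begin{Corollary}\label{cor:ZW}
Let $X\supset Y\supset S$ be as in \S\ref{sec:count}. Then
$Z_W\in V(S\cdot W)$ for every $W$.
\end{Corollary}

\begin{proof}
Let $j=S\cdot W$ and let $R$ be small. Since $z_0\in V(0)$,
Theorem~\ref{thm:wall} gives $B_R(Z_W,z_0)\in V(j)$. Applying $\sigma$,
we get $B_R(z_0,Z_W)\in V(j)$. By Lemma~\ref{lem:z} also
$B_R(z_0,Z_W-\pi Z_W)\in V(j)$. So the rational element
$B_R(z_0,\pi Z_W)$ lies in $V(j)$.

If $\pi Z_W\ne0$, let $\delta$ be its part of lowest degree. The part of
lowest degree of $B_R(z_0,\pi Z_W)$ is then $T_R\delta$, a nonzero
element of $\cR_-(j)$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(2)}\label{subsec:proof}
Fix $i$ and put $S=S_i$. Let $f\in\cR(k)$ be rational, with finitely
many terms in each range $\omega\cdot\beta\le d$. If $S\cdot\mu=k$, then
$Q^\mu f$ defines an element of $\cA$, and
$\pi_i(Q^\mu f)=Q^\mu\pi(f)$. Indeed, this holds for monomials by
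\eqref{eq:pi}. It holds in general because the $p_{S,k}$ are supported
on effective classes, so that each coefficient on either side is a
finite sum. Hence $\pi_iZ=\sum_WQ^W\pi(Z_W)=0$ by
Corollary~\ref{cor:ZW}.

In \eqref{eq:star} write $D=D'+mS$, where $D'$ does not involve $S$.
Expand the two factors as sums over $W$ and $W'$, and put
$R=(\rho+D')|_S$. Comparing \eqref{eq:wrec} with \eqref{eq:wm}, the sum
over $m$ gives
\[
 \bZ_\rho=\sum_{D',W,W'}w_\rho(D')\,
 t_1^{(\rho+D')\cdot W}t_2^{(\rho+D')\cdot W'}\,Q^{W+W'}\,B_R(Z_W,Z_{W'}).
\]
The rearrangement is allowed by (A2). By \eqref{eq:charge}, the monomial
$Q^\mu$ in front of $B_R(Z_W,Z_{W'})$ has
\[
 S\cdot\mu=S\cdot W+S\cdot W'-\chi(S,R).
\]
Corollary~\ref{cor:ZW} and Theorem~\ref{thm:wall} give
$B_R(Z_W,Z_{W'})\in V(S\cdot\mu)$. So $\pi_i$ kills every term, and
$\pi_i\bZ_\rho=0$. This completes the proof.

\begin{Remark}
Let $X$ be the canonical bundle of a del Pezzo surface. For any flux
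$R$, \eqref{eq:piprime} and Theorem~\ref{thm:sym} express $\bZ_R$ as a
finite linear combination of the $z_k$, with coefficients that are
finite sums of monomials in $Q$. The $z_k$ are the Wilson loop partition
functions of \cite{KKK}. A blow-up formula of this shape for arbitrary
flux was predicted by Wang \cite{Wa}.
\end{Remark}

\end{document}
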